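\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{X}{X}[section]
\newtheorem{corollary}[X]{Corollary}
\newtheorem{lemma}[X]{Lemma}
\newtheorem{proposition}[X]{Proposition}
\newtheorem{theorem}[X]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[X]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bt}{\mathbf t}
\newcommand{\bl}{\boldsymbol\ell}

\title{On primes in progressions beyond the square root: The exceptional residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Elliott--Halberstam estimate holds for moduli up to
$x^{37/69-\epsilon}$ in every residue class $0<|a|\leq x^{5/69}$, apart from
$(\log x)^{O(1)}$ exceptional values of $a$. The estimate carries absolute
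values, includes all moduli and saves any power of $\log x$. The main
ingredient is a new bound for trilinear forms with Kloosterman fractions,
which improves on those of Duke--Friedlander--Iwaniec and Bettin--Chandee.
\end{abstract}
\maketitle

\section{Introduction}

For a given residue $a$, the sum of $\psi(x;q,a)-x/\phi(q)$ over $q\leq Q$ is
understood for $Q$ almost as large as $x$. Fiorilli \cite{Fi} showed that even
its lower-order terms are explained by an approximation of Vaughan \cite{V}.
Far less is known about the absolute first moment
$$ \mathcal M(x;Q,a):=\sum_{\substack{q\leq Q\\ (q,a)=1}}
\Big|\psi(x;q,a)-\frac x{\phi(q)}\Big|. $$
The Elliott--Halberstam conjecture predicts that this is $O(x/(\log x)^A)$ for
$Q=x^{1-\epsilon}$. The classical result stops at the square root.

\begin{theorem}[Bombieri--Vinogradov]
\label{theorem BV}
For fixed $A,\epsilon>0$ we have
$$ \sum_{q\leq x^{1/2-\epsilon}}\max_{(a,q)=1}
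\Big|\psi(x;q,a)-\frac x{\phi(q)}\Big|\ll_{A,\epsilon}\frac x{(\log x)^A}. $$
\end{theorem}

The Generalized Riemann Hypothesis, a proof of which has recently been
announced (see \cite{Li}), gives the same exponent $\frac12$. The results that
go further all modify the problem. They replace the absolute values by
well-factorable weights \cite{BFI}, or save only a small factor \cite{BFI2}, or
keep only the moduli that factor conveniently \cite{Zh,Ma}. Maynard \cite{Ma}
reaches $x^{11/21-\epsilon}$ in this last way. The determinant method of
\cite{O2,LWW} reaches moduli $x^{1-o(1)}$ when the quotient $(n-a)/q$ is
restricted to products of primes from prescribed ranges \cite[Theorem 12]{Hu}.

We leave $\mathcal M(x;Q,a)$ unchanged, and show that the square root can be
passed for all residues outside a very small set.

\begin{theorem}
\label{theorem main}
Fix $A\geq 1$ and $\epsilon>0$.

(i) For all but $O_{A,\epsilon}((\log x)^{2A+6})$ integers
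$0<|a|\leq x^{5/69}$ we have
$$ \mathcal M\big(x;x^{\frac{37}{69}-\epsilon},a\big)\leq \frac x{(\log x)^A}. $$

(ii) For all but $O_{A,\epsilon}((\log x)^{2A+6})$ integers $0<|a|\leq x$ we have
$$ \mathcal M\big(x;x^{\frac{17}{33}-\epsilon},a\big)\leq \frac x{(\log x)^A}. $$
\end{theorem}

Here $37/69=0.5362\ldots$ and $17/33=0.5151\ldots$. For comparison, a
Barban--Davenport--Halberstam estimate of the best possible size $Qx\log x$
allows about $Q^2/x$ exceptional residues. At $Q=x^{37/69}$ this is $x^{5/69}$,
which is the whole range in (i).

\begin{remark}
The exceptional set depends on $x$, and the proof does not locate it. We
therefore obtain nothing for one prescribed residue such as $a=1$.
\end{remark}

Theorem \ref{theorem main} comes from an inequality for arbitrary sequences.
Vaughan's approximation records the contribution of the fractions with
denominator at most $R$. In the same spirit, for $f$ supported on $[1,x]$ we put
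$$ E_R(f;q,a):=\sum_{n\neq a}f(n)\Big(\mathbf 1_{q\mid n-a}
-\frac1q\sum_{\substack{d\mid q\\ d\leq R}}c_d(n-a)\Big), $$
where $c_d$ is the Ramanujan sum. As in \cite{Fi}, the term $n=a$ is left out.

\begin{theorem}
\label{theorem general}
Let $(\theta,\xi)$ be either $(\frac{37}{69},\frac5{69})$ or
$(\frac{17}{33},1)$, and fix $\epsilon>0$. There is $\eta>0$ with the following
property. For $x^{1/20}\leq R\leq x^{1/3}$, for any $f$, and for any set
$\mathcal A$ of at most $x^\eta$ integers $|a|\leq x^\xi$,
$$ \sum_{a\in\mathcal A}\Big(\sum_{q\leq x^{\theta-\epsilon}}|E_R(f;q,a)|\Big)^2
\ll_\epsilon x(\log x)^5\sum_n|f(n)|^2. $$
\end{theorem}

The right hand side is essentially the trivial bound for a single $a$. Thus
$x^\eta$ residues together cost no more than one.

The proof reduces to the trilinear forms
$$ \mathcal B_h:=\sum_{1\leq\ell\leq H}\ \mathop{\sum\sum}_{(m,n)=1}
\nu_\ell\,\alpha_m\beta_n\,e\Big(\frac{h\ell\overline m}{n}\Big)
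\qquad (h\in\Z_{\neq0}), $$
where $m\overline m\equiv1\bmod n$ and the coefficients are arbitrary complex
numbers. We write $\|\alpha\|$ for the $\ell^2$ norm. For $H=1$ and
$m,n\asymp N$, Duke, Friedlander and Iwaniec \cite{DFI} saved $N^{1/48}$ over
the trivial bound. The best estimate known to us saves $N^{1/20}$.

\begin{theorem}[{\cite[Theorem 1]{BC}}]
\label{theorem BC}
If $\alpha$ and $\beta$ are supported on $(M,2M]$ and $(N,2N]$, then
$$ \mathcal B_h\ll_\epsilon\|\alpha\|\|\beta\|\|\nu\|
\Big(1+\frac{|h|H}{MN}\Big)^{\frac12}
\Big((HMN)^{\frac7{20}+\epsilon}(M+N)^{\frac14}
+(HMN)^{\frac38+\epsilon}(HM+HN)^{\frac18}\Big). $$
\end{theorem}

This suffices for the exponent $17/33$. For $37/69$ we need a new bound. Let
$\vartheta=7/64$. By Kim and Sarnak \cite{KS}, the non-zero Laplace eigenvalues
of congruence subgroups of $\SL_2(\Z)$ are at least $\frac14-\vartheta^2$. Put
$$ \kappa:=\frac{1-2\vartheta}{6-2\vartheta}=\frac5{37},\qquad\text{so that}
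\qquad \frac1{2-\kappa}=\frac{37}{69},\qquad \frac\kappa{2-\kappa}=\frac5{69}. $$

\begin{theorem}
\label{theorem fractions}
For every $\epsilon>0$ there is $\delta>0$ such that if $\alpha$ and $\beta$
are supported on $(M,2M]$ and $(N,2N]$, and $H\leq(M+N)^{\kappa+\delta}$, then
$$ \mathcal B_1\ll_\epsilon\|\alpha\|\|\beta\|\|\nu\|\,
(M+N)^{1-\frac\kappa2+\epsilon}. $$
\end{theorem}

When $M=N$, this replaces the factor $N^{1-1/20}H^{7/20}$ of Theorem
\ref{theorem BC} by $N^{1-5/74}$. In particular the loss in $H$ disappears.
Proposition \ref{proposition fractions} gives a version with $h\neq1$. Theorem
\ref{theorem fractions} also extends the range $\theta<17/33$ obtained by
Bettin, Chandee and Radziwi\l\l\ \cite{BCR} for the twisted second moment of
$\zeta(s)$.

\begin{corollary}
\label{corollary zeta}
Fix $\theta<37/69$ and a smooth function $w$ supported on $[1,2]$. If
$a_n\ll_\epsilon n^\epsilon$ for all $\epsilon>0$, then
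\begin{multline*}
\int_\R|\zeta(\tfrac12+it)|^2\Big|\sum_{n\leq T^\theta}\frac{a_n}{n^{1/2+it}}\Big|^2
w\Big(\frac tT\Big)dt\\
=\sum_{m,n\leq T^\theta}\frac{a_m\overline{a_n}}{[m,n]}
\int_\R\Big(\log\frac{t(m,n)^2}{2\pi mn}+2\gamma\Big)w\Big(\frac tT\Big)dt+o(T).
\end{multline*}
\end{corollary}

\begin{remark}
Under Selberg's eigenvalue conjecture we may take $\vartheta=0$. The saving in
Theorem \ref{theorem fractions} is then $1/12$, and $37/69$ becomes $6/11$. A
saving of $1/12$ was announced in \cite{DRZ}; to our knowledge that claim was
withdrawn.
\end{remark}

Here is the idea behind Theorem \ref{theorem fractions}. We start with the
amplifier of \cite{DFI}. Two applications of Cauchy's inequality then produce
four Kloosterman fractions, whose variables run over a lattice of rank two. We
complete each primitive lattice point to a matrix $\gamma\in\SL_2(\Z)$. Up to
slowly varying factors, all four fractions become periodic functions of
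$\gamma$, so we can use the spectral gap where \cite{DFI,BC} use Weil's bound.
The period does not depend on $\ell$. The sums over $\ell$ can therefore be
handled by orthogonality, and this is why no power of $H$ is lost.

\begin{remark}
The near-orthogonality of divisor sums used in Section \ref{section residues}
goes back to Green's work on multiplicative functions \cite{Gr}; see also
\cite{GS,FR}. Those papers compare dilates of one divisor sum, while we compare
translates of different ones. Lemma \ref{lemma counting} is a simple instance
of the Poincar\'e series method of Grimmelt and Merikoski \cite{GM}.
Parametrizing configurations of lattice points by one matrix, which is then
equidistributed modulo many primes, is also a feature of \cite{O2,LWW,Hu}.
\end{remark}

Throughout, implied constants may depend on $\epsilon$. In Sections
\ref{section matrices} to \ref{section amplification}, the value of $\epsilon$
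may change from line to line.

\section{Counting matrices}
\label{section matrices}

Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$, and let $\|g\|$ be the Euclidean norm
of a matrix $g$.

\begin{lemma}
\label{lemma counting}
There is an absolute constant $J$ with the following property. Let $\Gamma'$ be
a congruence subgroup of $\Gamma$, and let $\omega:\Gamma/\Gamma'\to\C$ have
sum zero. Let $F$ be a smooth function on $M_2(\R)$, supported on
$\|g\|\leq c_0$. For $X\geq1$ and $g_1,g_2\in G$ we have
$$ \sum_{\gamma\in\Gamma}\omega(\gamma)F\Big(\frac{g_1^{-1}\gamma g_2}X\Big)
\ll_{c_0,\epsilon}\|F\|_{C^J}\,\|g_1\|\|g_2\|\,X^{1+2\vartheta+\epsilon}
\Big(\sum_{\gamma\in\Gamma/\Gamma'}|\omega(\gamma)|^2\Big)^{\frac12}. $$
\end{lemma}

\begin{proof}
Assume that $\|F\|_{C^J}\leq1$, and put $f(g)=F(g/X)$ for $g\in G$. Left and
right translations act linearly on $M_2(\R)$. Hence every left or right
derivative of $f$ of bounded order has the same form as $f$, with $F$ replaced
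by a function whose derivatives are $O(1)$.

Let $\pi$ be the permutation representation of $\Gamma$ on the space $V$ of
functions on $\Gamma/\Gamma'$ with sum zero. Let $\mathcal H$ be the space of
functions $P:G\to V$ with $P(\gamma g)=\pi(\gamma)P(g)$ that are square
integrable on $\Gamma\backslash G$. The group $G$ acts on $\mathcal H$ by right
translation $\mathcal R$. Now $\Gamma'$ contains some $\Gamma(D)$, and $V$ has
no invariant vector. So $\mathcal H$ embeds in a sum of copies of the
orthogonal complement of the constants in $L^2(\Gamma(D)\backslash G)$. Its
constituents are thus tempered, or are complementary series with parameter at
most $\vartheta$. By the standard bounds for matrix coefficients
(\cite{CHH}, \cite[\S2.5.1]{MV}), unit vectors $P,P'\in\mathcal H$ of weights
$j,k$ under $\mathrm{SO}(2)$ satisfy
$$ \langle\mathcal R(g)P,P'\rangle\ll(1+|j|)(1+|k|)\,\|g\|^{-1+2\vartheta+\epsilon}. $$
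Decompose $f$ by its left and right weights. The component of weights $(j,k)$
is supported on $\|g\|\leq c_0X$ and is $O((1+|j|)^{-3}(1+|k|)^{-3})$. The ball
$\|g\|\leq T$ has Haar measure $O(T^2)$. It follows that
\begin{equation}
\label{equation operator norm}
\|\mathcal R(f)\|_{\mathcal H\to\mathcal H}\ll X^{1+2\vartheta+\epsilon},
\end{equation}
and the same bound holds for the derivatives of $f$ of bounded order.

Let $\xi_1=\overline\omega$, and let $\xi_2$ be the projection to $V$ of the
indicator of the coset $\Gamma'$. Then
$\langle\pi(\gamma)\xi_2,\xi_1\rangle=\omega(\gamma)$ and $\|\xi_2\|\leq1$. For
fixed real $\varphi_1,\varphi_2\in C_c(G)$, define elements of $\mathcal H$ by
$$ P_j(g):=\sum_{\gamma\in\Gamma}\varphi_j(g_j^{-1}\gamma g)\,\pi(\gamma)^{-1}\xi_j. $$
The number of $\gamma$ for which $g_j^{-1}\gamma g_j$ lies in a fixed compact
set is $\ll\max_\gamma\operatorname{Im}(\gamma g_ji)\leq\|g_j\|^2$. Therefore
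$\|P_j\|\ll\|g_j\|\|\xi_j\|$. Unfolding gives
$$ \langle\mathcal R(f)P_2,P_1\rangle=\iint\varphi_1(z_1)\varphi_2(z_2)\,
\mathcal T(z_1,z_2)\,dz_1dz_2,\qquad
\mathcal T(z_1,z_2):=\sum_{\gamma\in\Gamma}\omega(\gamma)
f(z_1^{-1}g_1^{-1}\gamma g_2z_2). $$

Finally, a parametrix for a power of an elliptic operator provides finitely
many left-invariant differential operators $\mathcal D_k$ and real functions
$\varphi^{(k)}\in C_c(G)$ such that $u(1)=\sum_k\int\varphi^{(k)}\mathcal D_ku$
for every smooth $u$ on $G$. We apply this to $\mathcal T$ in both variables.
It expresses $\mathcal T(1,1)$ as a sum of $O(1)$ inner products
$\langle\mathcal R(\tilde f)P_2,P_1\rangle$, where each $\tilde f$ is a
derivative of $f$. The lemma now follows from \eqref{equation operator norm}.
\end{proof}

The next lemma turns Kloosterman fractions into periodic functions on $\Gamma$.
Write $\gamma\in\Gamma$ as $\binom{\mathbf k}{\mathbf r}$, with rows
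$\mathbf k$ and $\mathbf r$, and let
$U=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

\begin{lemma}
\label{lemma periodic}
Let $\mathbf x,\mathbf y\in\Z^2$ be columns with
$D=\det(\mathbf x,\mathbf y)\neq0$, and let $L=\Z\mathbf x+\Z\mathbf y$. Put
$m=\mathbf{kx}$ and $n=\mathbf{ky}$. The lattice $\gamma L$ determines whether
$(m,n)=1$. In that case it also determines a class $j(\gamma)\bmod D$ such that
$j(U\gamma)=j(\gamma)+1$ and, if $n>0$,
$$ \frac{\overline m}n\equiv\frac1D\Big(\frac{\mathbf{ry}}{\mathbf{ky}}-j(\gamma)\Big)
\pmod 1. $$
\end{lemma}

\begin{proof}
The projection of $\gamma L$ to the first coordinate is $(m,n)\Z$. Suppose that
$m\overline m-ns=1$. Since $m\,\mathbf{ry}-n\,\mathbf{rx}=D$, we have
$(\mathbf{rx},\mathbf{ry})=D(s,\overline m)+j(m,n)$ for some $j\in\Z$. This
gives the displayed formula. It also shows that
$\gamma L=\Z\binom1j+\Z\binom0D$, which gives the other claims.
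\end{proof}

\section{The sum over a lattice}
\label{section lattice}

In this section and the next, $N$ is large and
\begin{equation}
\label{equation ranges}
N^{\frac1{100}}\leq W\leq N^{\frac14},\qquad 1\leq H\leq W,\qquad 0<|h|H\leq W^2.
\end{equation}
Fix a smooth $\Phi:\R\to[0,1]$ which equals $1$ on $[1,4]$ and is supported on
$[\frac12,5]$. Let $\mathcal P$ be the set of primes in $(W,1.01W]$ which do
not divide $h$, and put
$$ V(m,n):=\mathbf 1_{(m,n)=1}\sum_{1\leq\ell\leq H}\nu_\ell\,
e\Big(\frac{h\ell\overline m}n\Big). $$
A \emph{configuration} is a tuple $\bt=(u,v,w,u',v',w')$ of integers with
$$ u,v,u',v'\in\mathcal P,\qquad u\neq v,\quad u'\neq v',\quad
\{u,v\}\neq\{u',v'\},\qquad 0<|w|,|w'|<W. $$
We set $\iota(\bt)=1$ if the four primes are distinct, and $\iota(\bt)=W$
otherwise. To $\bt$ we attach the lattice of rank two
$$ \Lambda_\bt:=\{(m_1,m_2,n,n')\in\Z^4:\ um_1-vm_2=wn,\ \ u'm_1-v'm_2=w'n'\}. $$
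Let $\rho(\bt)$ be the length of its shortest non-zero vector, and define
$$ S(\bt):=\sum_{\Lambda_\bt}\Phi\Big(\frac{m_1}N\Big)\Phi\Big(\frac{m_2}N\Big)
\Phi\Big(\frac nN\Big)\Phi\Big(\frac{n'}N\Big)
V(m_1,n)\overline{V(m_2,n)}\,\overline{V(m_1,n')}V(m_2,n'). $$

\begin{lemma}
\label{lemma one configuration}
For every configuration we have
$$ S(\bt)\ll N^\epsilon\|\nu\|^4\,W^4\Big(\frac{\iota(\bt)}{|ww'|}\Big)^{\frac12}
\Big(\frac N{\rho(\bt)}\Big)^{1+2\vartheta}. $$
\end{lemma}

\begin{proof}
\emph{Coordinates.} The covolume $\mathcal V$ of $\Lambda_\bt$ is at most the
product of the lengths of $(u,v,w)$ and $(u',v',w')$. So
$\rho(\bt)^2\ll\mathcal V\ll W^2$. We use a reduced basis to identify
$\Lambda_\bt$ with the rows $\mathbf k\in\Z^2$. The length of the point
$\mathbf k$ is then $\mathcal V^{1/2}|\mathbf kg_2|$, for some $g_2\in G$ with
\begin{equation}
\label{equation g2}
\|g_2\|\ll\mathcal V^{\frac12}/\rho(\bt).
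\end{equation}
Its coordinates are $m_1=\mathbf{kx}_1$, $m_2=\mathbf{kx}_2$, $n=\mathbf{ky}$
and $n'=\mathbf{ky}'$, for certain integer columns with
$u\mathbf x_1-v\mathbf x_2=w\mathbf y$ and
$u'\mathbf x_1-v'\mathbf x_2=w'\mathbf y'$.

Let $\Delta=|\det(\mathbf x_1,\mathbf x_2)|$. This is the index of the kernel
of a map $\Z^2\to\Z/w\Z\times\Z/w'\Z$ whose two components are surjective.
Hence $w\mid\Delta$, $w'\mid\Delta$ and $\Delta\mid ww'$. Consider the pairs
$(\mathbf x_1,\mathbf y)$, $(\mathbf x_2,\mathbf y)$,
$(\mathbf x_1,\mathbf y')$, $(\mathbf x_2,\mathbf y')$. They span lattices
$L_1,\dots,L_4$, and their determinants satisfy
\begin{equation}
\label{equation determinants}
|D_1|=v\frac\Delta{|w|},\qquad|D_2|=u\frac\Delta{|w|},\qquad
|D_3|=v'\frac\Delta{|w'|},\qquad|D_4|=u'\frac\Delta{|w'|}.
\end{equation}
Let $\Gamma'$ be the subgroup of $\Gamma$ which stabilizes each $L_j$. It is a
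congruence subgroup. The lattice $L_1+L_2$ has index $\Delta/|w|$ in $\Z^2$,
and it contains $L_1$ and $L_2$ with indices $v$ and $u$. The analogous
statement holds for $L_3+L_4$. A lattice of rank two has $O(d^{1+\epsilon})$
sublattices of index $d$. Counting the possible images of $(L_1,\dots,L_4)$, we
obtain
\begin{equation}
\label{equation index}
I:=[\Gamma:\Gamma']\ll N^\epsilon\,W^4\Delta^2/|ww'|.
\end{equation}

\emph{The periodic factors.} Only primitive $\mathbf k$ contribute to $S(\bt)$.
Each of them is the first row of some $\gamma\in\Gamma$, which is unique up to
left multiplication by a power of $U$. Put $z=\mathbf{ry}/\mathbf{ky}$ and
$z'=\mathbf{ry}'/\mathbf{ky}'$. By Lemma \ref{lemma periodic}, the product of
the four factors $V$ equals
$$ \sum_{\bl\in[1,H]^4}\nu_{\ell_1}\overline{\nu_{\ell_2}}\,\overline{\nu_{\ell_3}}
\nu_{\ell_4}\;\omega_{\bl}(\gamma)\,e(\lambda_{\bl}z+\lambda'_{\bl}z'), $$
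where
$$ \lambda_{\bl}=h\Big(\frac{\ell_1}{D_1}-\frac{\ell_2}{D_2}\Big),\qquad
\lambda'_{\bl}=h\Big(\frac{\ell_4}{D_4}-\frac{\ell_3}{D_3}\Big). $$
Here $\omega_{\bl}$ is a function on $\Gamma/\Gamma'$ which includes the
coprimality conditions. It satisfies $|\omega_{\bl}|\leq1$ and
$$ \omega_{\bl}(U\gamma)=e(-\lambda_{\bl}-\lambda'_{\bl})\,\omega_{\bl}(\gamma). $$

The integers $h$, $\Delta$ and $\ell_j$ have no prime factor in $\mathcal P$.
At least two primes occur exactly once in the list $v,u,v',u'$. If $p$ is such
a prime and $p\mid D_j$, then $\lambda_{\bl}+\lambda'_{\bl}$ is not
$p$-integral. Its class modulo $1$ determines $\ell_j$ modulo $p$, and hence
determines $\ell_j$. If a prime occurs twice, then this class and one of the
two remaining $\ell_j$ determine the other. Thus the eigenvalue
$e(-\lambda_{\bl}-\lambda'_{\bl})$ is never $1$, and each eigenvalue belongs to
at most $\iota(\bt)$ quadruples $\bl$. Since $U$ permutes $\Gamma/\Gamma'$,
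every $\omega_{\bl}$ has sum zero, and for all complex $c_{\bl}$,
\begin{equation}
\label{equation orthogonality}
\sum_{\gamma\in\Gamma/\Gamma'}\Big|\sum_{\bl}c_{\bl}\,\omega_{\bl}(\gamma)\Big|^2
\leq\iota(\bt)\,I\sum_{\bl}|c_{\bl}|^2.
\end{equation}

\emph{The smooth factors.} Let $\Xi=\lceil W^2/\Delta\rceil\leq2W^2/\Delta$. By
\eqref{equation ranges} and \eqref{equation determinants}, we have
$|\lambda_{\bl}|,|\lambda'_{\bl}|\leq2\Xi$. Fix a smooth $\Phi_0$, supported on
$[-1,1]$, whose integer translates sum to $1$. Replacing $\gamma$ by $U\gamma$
increases $z$ by $1$. We may therefore replace the sum over $\mathbf k$ by a
sum over all $\gamma\in\Gamma$ and all integers $0\leq t<\Xi$, with the weight
$\Phi_0(\Xi z-t)$.

Fix $t$, and put $s=\Xi z-t$ and $s'=\Xi z'-t$. Also put
$$ g_1^{-1}=\begin{pmatrix}\Xi^{-1/2}&0\\-t\,\Xi^{-1/2}&\Xi^{1/2}\end{pmatrix},
\qquad X=\frac N{(\mathcal V\Xi)^{1/2}}. $$
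Then $\|g_1\|\ll\Xi^{1/2}$ and $X\gg N/W^2$, so that $X\geq1$. Let
$\mathbf a,\mathbf b$ be the rows of $g_1^{-1}\gamma g_2/X$. For each
$\mathbf x\in\{\mathbf x_1,\mathbf x_2,\mathbf y,\mathbf y'\}$, the column
$\tilde{\mathbf x}=\mathcal V^{-1/2}g_2^{-1}\mathbf x$ has length at most $1$,
and $\mathbf{kx}/N=\mathbf a\tilde{\mathbf x}$. Moreover
$$ s=\frac{\mathbf b\tilde{\mathbf y}}{\mathbf a\tilde{\mathbf y}},\qquad
s'=\frac{\mathbf b\tilde{\mathbf y}'}{\mathbf a\tilde{\mathbf y}'}. $$
On the support of the weights, both denominators are at least $\frac12$, and
$|\mathbf a|\ll1$, $|s|\leq1$. Since $\det(\mathbf a,\mathbf b)=X^{-2}\leq1$,
we also have $|\mathbf b|\ll1$ there. We may thus insert a smooth cutoff in
$\mathbf b$ without changing the sum. For $j,k\geq0$, the product of this
cutoff, the four factors $\Phi$ and $\Phi_0(s)s^j(s')^k$ is then a function
$F_{j,k}(g_1^{-1}\gamma g_2/X)$. It has uniformly bounded support, and
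$\|F_{j,k}\|_{C^J}\ll C^{j+k}$ for an absolute constant $C$.

Now expand
$$ e(\lambda_{\bl}z+\lambda'_{\bl}z')
=e\Big(\frac{(\lambda_{\bl}+\lambda'_{\bl})t}\Xi\Big)\sum_{j,k\geq0}
\frac{(2\pi i)^{j+k}}{j!\,k!}\Big(\frac{\lambda_{\bl}}\Xi\Big)^j
\Big(\frac{\lambda'_{\bl}}\Xi\Big)^ks^j(s')^k. $$
For each $t,j,k$ we apply Lemma \ref{lemma counting}, with the whole sum over
$\bl$ as the function $\omega$, and we use \eqref{equation orthogonality}. The
sum over $j,k$ converges, and we find that
$$ S(\bt)\ll\Xi\cdot\Xi^{\frac12}\|g_2\|\,X^{1+2\vartheta+\epsilon}\,
(\iota(\bt)I)^{\frac12}\|\nu\|^4. $$
By \eqref{equation g2}, both $\Xi^{1/2}\|g_2\|X$ and $X$ are $O(N/\rho(\bt))$.
The lemma follows from \eqref{equation index} and the bound $\Xi\Delta\ll W^2$.
\end{proof}

Typically $\rho(\bt)\asymp W$. We now check that shorter vectors are rare.

\begin{lemma}
\label{lemma all configurations}
Summing over all configurations, we have
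$$ \sum_\bt|S(\bt)|\ll\|\nu\|^4N^{1+2\vartheta+\epsilon}W^{8-2\vartheta}. $$
\end{lemma}

\begin{proof}
Let $1\leq W_1,W_2,T\leq W$. We claim that
\begin{equation}
\label{equation short vectors}
\sum_{\substack{|w|\leq W_1,\ |w'|\leq W_2\\ \rho(\bt)\leq T}}\iota(\bt)
\ll N^\epsilon W^2W_1W_2T^2.
\end{equation}
Suppose that $(m_1,m_2,n,n')\in\Lambda_\bt$ is non-zero and has length at most
$T$. Then $\mu:=\max(|m_1|,|m_2|)$ lies in $[1,T]$. As $u$ and $v$ are distinct
primes exceeding $T$, we have
$$ 0<|um_1-vm_2|\leq W_1T. $$
Given $m_1,m_2$ and one of $u,v$, there are $O(W_1T/\mu)$ choices for the other
prime. This is clear if its coefficient is at least $\mu/2$ in absolute value.
If not, then $|um_1-vm_2|\gg W\mu$. In that case a solution exists only when
$W\ll W_1T/\mu$, and the trivial count suffices. Once $u$ and $v$ are chosen,
$w$ divides $um_1-vm_2$, so it has $O(N^\epsilon)$ possible values.

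The same argument applies to $(u',v',w')$. When $\iota(\bt)=W$, one of $u',v'$
is already determined up to two choices, which saves a factor $W$. The left
hand side of \eqref{equation short vectors} is therefore
$$ \ll N^\epsilon\sum_{m_1,m_2}\frac{WW_1T}\mu\cdot\frac{WW_2T}\mu, $$
and the claim follows. For $T=W$, the bound \eqref{equation short vectors} holds
trivially even without the condition on $\rho(\bt)$.

Splitting $|w|$, $|w'|$ and $\min(\rho(\bt),W)$ into dyadic ranges, we deduce
that
$$ \sum_\bt\frac{\iota(\bt)}{|ww'|^{1/2}\rho(\bt)^{1+2\vartheta}}
\ll N^\epsilon W^{4-2\vartheta}. $$
It remains to apply Lemma \ref{lemma one configuration}.
\end{proof}

\section{The amplification}
\label{section amplification}

\begin{proposition}
\label{proposition fractions}
Assume \eqref{equation ranges}, and let $\alpha,\beta$ be supported on
$(N,4N]$. Then
$$ \mathcal B_h\ll\|\alpha\|\|\beta\|\|\nu\|\,N^\epsilon
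\Big(NW^{-\frac12}+N^{\frac34+\frac\vartheta2}W^{1-\frac\vartheta2}\Big). $$
When $W=N^\kappa$, both terms in parentheses equal $N^{1-\kappa/2}$.
\end{proposition}

\begin{proof}
After splitting $\alpha$ into $O(1)$ pieces, we may assume that it is supported
on $(M,1.01M]$ with $N\leq M\leq4N$. For $n\asymp N$, there are $\gg W/\log W$
primes $u\in\mathcal P$ which do not divide $n$. Cauchy's inequality over the
classes $b\bmod n$ gives
$$ \Big|\sum_m\alpha_mV(m,n)\Big|^2\ll\frac{N^{1+\epsilon}}{W^2}\sum_{b\bmod n}
\Big|\mathop{\sum\sum}_{\substack{u\in\mathcal P,\ u\nmid n\\ um\equiv b\bmod n}}
\alpha_mV(m,n)\Big|^2. $$
We sum this against $\Phi(n/N)$ and open the square. The resulting terms satisfy
$um_1-vm_2=wn$, where
$$ |w|\leq(1.01^2-1)\,WM/n<W. $$
If $w\neq0$, then $u\neq v$, since $u\nmid wn$. Conversely, if $u\neq v$ and
$(m_1m_2,n)=1$, then the equation forces $(uv,n)=1$. Hence, by Cauchy's
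inequality in $n$,
\begin{equation}
\label{equation first cauchy}
|\mathcal B_h|^2\ll\|\beta\|^2\frac{N^{1+\epsilon}}{W^2}
\Big(\mathcal D+\Big|\sum_{m_1,m_2}\alpha_{m_1}\overline{\alpha_{m_2}}
K(m_1,m_2)\Big|\Big).
\end{equation}
Here $\mathcal D$ is the contribution of $w=0$, and $K$ is the sum, over
$u\neq v$ in $\mathcal P$, of
$$ K_{u,v}(m_1,m_2):=\mathop{\sum\sum}_{\substack{0<|w|<W,\ n\geq1\\ um_1-vm_2=wn}}
\Phi\Big(\frac nN\Big)V(m_1,n)\overline{V(m_2,n)}. $$

We first bound $\mathcal D$. The reciprocity law
$\overline m/n\equiv-\overline n/m+1/(mn)\bmod1$ shows that, for coprime
$m,n\asymp N$,
$$ V(m,n)=\sum_{\ell\leq H}\nu_\ell\,e\Big(-\frac{h\ell\overline n}m\Big)+O(\|\nu\|). $$
The integers $h\ell$ are distinct modulo $m$, so Parseval's identity gives
$\sum_n\Phi(n/N)|V(m,n)|^2\ll N\|\nu\|^2$. An integer has $O(N^\epsilon)$
representations as $um$. Therefore
\begin{equation}
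\label{equation first diagonal}
\mathcal D\ll N^\epsilon W\sum_m|\alpha_m|^2\sum_n\Phi\Big(\frac nN\Big)|V(m,n)|^2
\ll N^{1+\epsilon}W\|\alpha\|^2\|\nu\|^2.
\end{equation}

The remaining sum in \eqref{equation first cauchy} is at most
$\|\alpha\|^2\mathcal K^{1/2}$ in absolute value, where
$$ \mathcal K:=\sum_{m_1,m_2}\Phi\Big(\frac{m_1}N\Big)\Phi\Big(\frac{m_2}N\Big)
|K(m_1,m_2)|^2. $$
We open this square as well. The products $K_{u,v}\overline{K_{u',v'}}$ with
$\{u,v\}\neq\{u',v'\}$ contribute exactly $\sum_\bt S(\bt)$. By Cauchy's
inequality and the divisor bound, the other products contribute
$$ \ll N^\epsilon\sum_{u\neq v}\ \sum_{n\asymp N}\
\sum_{\substack{m_1,m_2\asymp N\\ um_1\equiv vm_2\bmod n}}|V(m_1,n)V(m_2,n)|^2. $$
In a non-zero term, put $b=\overline{um_1}\bmod n$. Then
$\overline{m_1}\equiv ub$ and $\overline{m_2}\equiv vb$, and each $b$ arises
from $O(1)$ pairs $(m_1,m_2)$. The inner sum is thus
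$$ \ll\sum_{b\bmod n}\Big|\sum_{\ell_1,\ell_2\leq H}\nu_{\ell_1}\nu_{\ell_2}\,
e\Big(\frac{bh(u\ell_1+v\ell_2)}n\Big)\Big|^2=n\|\nu\|^4. $$
Indeed the integers $h(u\ell_1+v\ell_2)$ are distinct and of size $O(W^3)$, so
they are distinct modulo $n$. With Lemma \ref{lemma all configurations}, we
conclude that
$$ \mathcal K\ll N^\epsilon\|\nu\|^4\big(N^2W^2+N^{1+2\vartheta}W^{8-2\vartheta}\big). $$
We insert this bound and \eqref{equation first diagonal} in
\eqref{equation first cauchy}, and the proposition follows.
\end{proof}

\section{The average over residues}
\label{section residues}

Let $\theta$, $\xi$, $\epsilon$ and $R$ be as in Theorem \ref{theorem general},
and let $\frac12\leq Q\leq x^{\theta-\epsilon}$. For each $|a|\leq x^\xi$, take
arbitrary complex numbers $|\sigma_{q,a}|\leq1$, supported on $Q<q\leq2Q$. Since
$\mathbf 1_{q\mid n}=q^{-1}\sum_{d\mid q}c_d(n)$, we can write
$$ G_a(n):=\sum_{q\mid n-a}\sigma_{q,a}=\sum_{d\leq2Q}b_{d,a}\,c_d(n-a),
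\qquad b_{d,a}:=\sum_{d\mid q}\frac{\sigma_{q,a}}q\ll\frac1d. $$
Let $M_a(n)$ be the part of this expansion with $d\leq R$, and put
$$ g_a(n):=\mathbf 1_{n\neq a}\big(G_a(n)-M_a(n)\big). $$
Fix a Schwartz function $\Psi\geq\mathbf 1_{[0,1]}$ whose Fourier transform is
supported on $(-1,1)$. We use the inner product
$\langle g,g'\rangle=\sum_{n\in\Z}\Psi(n/x)g(n)\overline{g'(n)}$.

\begin{lemma}
\label{lemma orthogonal}
We have $\langle g_a,g_a\rangle\ll x(\log x)^3$. Moreover, there is
$\eta=\eta(\epsilon)>0$ such that $\langle g_a,g_{a'}\rangle\ll x^{1-\eta}$
whenever $a\neq a'$.
\end{lemma}

\begin{proof}
Put $h=a'-a$. Two distinct fractions with denominators at most $R$ and $2Q$ are
more than $1/x$ apart. By Poisson summation,
\begin{equation}
\label{equation major arcs}
\langle M_a,M_{a'}\rangle=\langle M_a,G_{a'}\rangle=\langle G_a,M_{a'}\rangle
=x\widehat\Psi(0)\sum_{d\leq R}b_{d,a}\overline{b_{d,a'}}\,c_d(h).
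\end{equation}
For $a=a'$ this is $O(x\log x)$. Since $|G_a(n)|\leq\tau(|n-a|)$ for $n\neq a$,
the first claim follows.

Now let $h\neq0$. The congruences $n\equiv a\bmod q$ and $n\equiv a'\bmod q'$
are compatible only when $d=(q,q')$ divides $h$. Write $q=dm$ and $q'=dm'$. The
congruences then amount to $n\equiv a+hm\overline m\bmod dmm'$, where
$\overline m$ is the inverse of $m$ modulo $m'$. We apply Poisson summation to
$\langle G_a,G_{a'}\rangle$. The zero frequencies give $x\widehat\Psi(0)$ times
the mean value of $G_a\overline{G_{a'}}$, and this mean value is
$\sum_db_{d,a}\overline{b_{d,a'}}c_d(h)$. The other frequencies give
$$ \mathcal O:=\sum_{d\mid h}\ \mathop{\sum\sum}_{(m,m')=1}
\sigma_{dm,a}\overline{\sigma_{dm',a'}}\,\frac x{dmm'}\sum_{\ell\neq0}
\Theta\Big(\frac{\ell x}{dmm'}\Big)e\Big(\frac{(h/d)\ell\overline m}{m'}\Big), $$
where $\Theta(t):=\widehat\Psi(t)e(ta/x)$. We have $G_a(a)-M_a(a)\ll Q$. The
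bound $|c_d(h)|\leq(d,h)$ shows that $G_{a'}(a)-M_{a'}(a)\ll x^{o(1)}$. Removing
the terms $n=a$ and $n=a'$ thus costs $O(Qx^{o(1)})$. Together with
\eqref{equation major arcs}, this yields
$$ \langle g_a,g_{a'}\rangle\ll x\sum_{d>R}\frac{(d,h)}{d^2}+Qx^{o(1)}+|\mathcal O|
\ll x^{o(1)}\Big(\frac xR+Q\Big)+|\mathcal O|. $$

It remains to bound $\mathcal O$. Fix $d\mid h$, and put $N=Q/d$ and
$H=4Q^2/(dx)$. Only $|\ell|\leq H$ contribute, so we may assume that $H\geq1$.
Then $N\geq x/(4Q)$ is large. The function $\Theta$ has compact support and
bounded derivatives, and it is evaluated at points with $|t|\geq1/x$. Mellin
inversion therefore separates $\ell$, $m$ and $m'$ at the cost of a factor
$O(\log x)$. We are left with forms $\mathcal B_{\pm h/d}$ in which
$\alpha,\beta$ are supported on $(N,2N]$ and
$$ \|\alpha\|\|\beta\|\|\nu\|\ll\frac xQ\,H^{\frac12}\ll x^{\frac12}. $$

Suppose first that $\theta=1/(2-\kappa)$ and $\xi=\kappa\theta$. Then
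$Q^{2-\kappa}\leq x^{1-\epsilon}$ and $x^\xi Q^{2-2\kappa}\leq x^{1-\epsilon}$.
These inequalities give $H\leq N^\kappa$ and $|h/d|H\leq N^{2\kappa}$. So
Proposition \ref{proposition fractions} applies with $W=N^\kappa$, and
$$ \mathcal O\ll x^{\frac12+o(1)}Q^{1-\frac\kappa2}\ll x^{1-\frac\epsilon2}. $$

Suppose next that $\theta=17/33$ and $\xi=1$. Then $|h/d|H\ll N^2$, and Theorem
\ref{theorem BC} gives
$$ \mathcal O\ll x^{o(1)}\big(x^{\frac3{20}}Q^{\frac{33}{20}}+Q^{\frac{15}8}\big). $$
This again saves a power of $x$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem general}]
Split the moduli into $O(\log x)$ ranges $Q<q\leq2Q$. In a given range, choose
the $\sigma_{q,a}$ so that
$$ Y_a:=\sum_{Q<q\leq2Q}|E_R(f;q,a)|=\sum_nf(n)g_a(n). $$
By Cauchy's inequality and Lemma \ref{lemma orthogonal},
$$ \Big(\sum_{a\in\mathcal A}Y_a^2\Big)^2
\leq\|f\|^2\sum_{a,a'\in\mathcal A}Y_aY_{a'}\langle g_a,g_{a'}\rangle
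\ll\|f\|^2\big(x(\log x)^3+|\mathcal A|x^{1-\eta}\big)\sum_{a\in\mathcal A}Y_a^2. $$
Hence $\sum_aY_a^2\ll x(\log x)^3\|f\|^2$. Recombining the ranges costs a factor
$O((\log x)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem main}]
Take $f=\Lambda\mathbf 1_{[1,x]}$, $R=x^{1/16}$ and $Q=x^{\theta-\epsilon}$. The
identity $c_d(n)=\sum_{k\mid(d,n)}k\mu(d/k)$ gives
$$ E_R(f;q,a)=\psi(x;q,a)-\frac1q\sum_{\substack{d\mid q\\ d\leq R}}\sum_{k\mid d}
k\mu\Big(\frac dk\Big)\psi(x;k,a)+O(\log x). $$
For $(q,a)=1$, we replace $\psi(x;k,a)$ by $x/\phi(k)$. Summed over $q\leq Q$,
the error is
\begin{equation}
\label{equation small moduli}
\ll(\log x)^2\sum_{k\leq R}\max_{(b,k)=1}\Big|\psi(x;k,b)-\frac x{\phi(k)}\Big|,
\end{equation}
which is $O(x/(\log x)^{A+1})$ by Theorem \ref{theorem BV}. The double sum
becomes
$$ \frac xq\sum_{\substack{d\mid q\\ d\leq R}}\frac{\mu^2(d)}{\phi(d)}
=\frac x{\phi(q)}-\frac xq\sum_{\substack{d\mid q\\ d>R}}\frac{\mu^2(d)}{\phi(d)}. $$
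The left hand side is the main term of Vaughan's approximation. The last term
on the right sums over $q\leq Q$ to $O(x(\log x)/R)$. Thus, uniformly in $a$,
$$ \mathcal M(x;Q,a)\leq\sum_{q\leq Q}|E_R(f;q,a)|+O\Big(\frac x{(\log x)^{A+1}}\Big). $$

Let $\mathcal A$ be any set of at most $x^\eta$ exceptional residues. Since
$\|f\|^2\ll x\log x$, Theorem \ref{theorem general} shows that
$|\mathcal A|\ll(\log x)^{2A+6}$. For large $x$ this is less than $x^\eta-1$.
The same bound therefore holds for the whole exceptional set.
\end{proof}

\begin{remark}
If the Dirichlet $L$-functions have no zeros in $\Re(s)>7/8$, as is shown in
\cite{O1}, then \eqref{equation small moduli} is $O(x^{15/16}(\log x)^4)$. For
every small enough $\delta>0$, the same proof then gives
$\mathcal M(x;x^{\theta-\epsilon},a)\leq x^{1-\delta}$ for all but
$O(x^{2\delta}(\log x)^6)$ residues $0<|a|\leq x^\xi$.
\end{remark}

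\section{Further proofs}

\begin{proof}[Proof of Theorem \ref{theorem fractions}]
Let $X=\max(M,N)$ and $Y=\min(M,N)$. We may assume that $X$ is large.

Suppose first that $Y\leq X^{1-\kappa}$. Define $V(m,n)$ as in Section
\ref{section lattice}, with $h=1$. We sum the longer variable over complete
systems of residues modulo the shorter one, using the reciprocity law if $M<N$.
This gives $\sum_{m,n}|V(m,n)|^2\ll X(Y+H)\|\nu\|^2\ll X^{2-\kappa}\|\nu\|^2$.
The theorem then follows from Cauchy's inequality.

Now suppose that $Y>X^{1-\kappa}$, and put $Z=X^{1+\delta}$. If
$s\in(Z/M,2Z/M]$ and $t\in(Z/N,2Z/N]$ are distinct primes with $s\nmid n$ and
$t\nmid m$, then
$$ e\Big(\frac{\ell\overline m}n\Big)=e\Big(\frac{st\ell\,\overline{sm}}{tn}\Big),
\qquad sm,\,tn\in(Z,4Z]. $$
The integers $m$ and $n$ have $O_\delta(1)$ prime factors exceeding $X^\delta$.
We can therefore split $\alpha$ and $\beta$ into $O_\delta(1)$ pieces, in such a
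way that one choice of $(s,t)$ works for each pair of pieces. We have
$st\leq4X^{\kappa+2\delta}$. So Proposition \ref{proposition fractions} applies
with $Z$ in place of $N$, with $h=st$ and with $W=X^{\kappa+2\delta}$. It gives
$\mathcal B_1\ll_\delta\|\alpha\|\|\beta\|\|\nu\|X^{1-\kappa/2+O(\delta)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary zeta}]
Suppose that
$\mathcal B_1\ll\|\alpha\|\|\beta\|\|\nu\|(M+N)^{1/2+r+\epsilon}H^t$ for
$H\ll(MN)^{(1/2-r)/(1+2t)+\epsilon}$. Then \cite[Theorem 2]{BCR} gives the
stated formula for
$$ \theta<\frac12+\frac{1/2-r}{1+2(r+2t)}. $$
By Theorem \ref{theorem fractions} we may take $r=(1-\kappa)/2$ and $t=0$. The
range becomes $\theta<1/(2-\kappa)=37/69$.
\end{proof}

\end{document}
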